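\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\ZZ{\mathbb Z}
\newcommand\FF{\mathbb F}
\newcommand\EE{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\TT{\mathbb T}
\newcommand\cC{\mathcal C}
\newcommand\cR{\mathcal R}
\newcommand\eps{\epsilon}
\newcommand\nf{\operatorname{nf}}

\begin{document}
\title{Horospherical averages and ergodic theorems for free solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove maximal inequalities and pointwise ergodic theorems for the uniform averages on word-metric spheres and balls in free solvable groups of large rank. In particular, the ball averaging problem has a positive answer for some finitely generated amenable groups of exponential growth, and even for metabelian ones. The proof carries the horospherical method of Bowen and Nevo over to groups which look like trees only in a statistical sense.
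\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be an infinite group with a finite symmetric generating set, and let $S_n$ and $B_n$ be the sphere and the ball of radius $n$ about the identity. Given a measure-preserving action of $G$ on a $\sigma$-finite space $X$, write $\pi(g)f(x)=f(g^{-1}x)$ and
$$\sigma_nf:=\frac1{|S_n|}\sum_{g\in S_n}\pi(g)f,\qquad \beta_nf:=\frac1{|B_n|}\sum_{g\in B_n}\pi(g)f.$$
The sequence $\{\beta_n\}$ is {\em pointwise ergodic in $L^p$} if, whenever $X$ is a probability space and $f\in L^p(X)$, the functions $\beta_nf$ tend almost everywhere and in norm to the conditional expectation $\EE[f|G]$ on the invariant sets. The {\em ball averaging problem}, formulated and surveyed by Nevo in \cite{Ne06}, asks when this happens. Its companion asks when $f\mapsto\sup_n\beta_n|f|$ is bounded on $L^p$. For the action of $G$ on itself by right translations, this is the Hardy--Littlewood maximal operator of $G$.

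Positive answers are known at two extremes. In groups of polynomial growth the balls are doubling F\o lner sets, and the classical arguments apply \cite{Te07,Br14,Ne06}. In free groups, convergence of the even spherical averages was obtained by spectral theory in \cite{Ne94,NS94}, by Markov operators in \cite{Bu02}, and by averaging along horospheres in \cite{BN09}. Maximal inequalities for hyperbolic groups are proved in \cite{BN13}, and pointwise theorems for Fuchsian groups in \cite{BKS23}. Fujiwara and Nevo \cite{FN25} bound the Hardy--Littlewood operator on many other non-amenable groups.

Amenable groups of exponential growth fall between these cases. Their balls are not F\o lner sets, so Lindenstrauss' theorem \cite{Li01} does not apply. Their averaging operators have norm one on $\ell^2(G)$, so there is no spectral decay to use. The Hardy--Littlewood inequality does hold on certain non-unimodular solvable Lie groups \cite{ADY96}. In the discrete case the evidence has been negative: Fujiwara \cite{Fu26} recently gave counterexamples to Hardy--Littlewood inequalities for word metrics on the lamplighter group and on $BS(1,n)$. To our knowledge, it has been open whether either problem has a positive answer for even one finitely generated amenable group of exponential growth. We show that both do.

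\subsection{Statement of the main theorems}

Let $\FF$ be the free group on $r$ generators. The generators and their inverses are called {\em letters}, and every quotient of $\FF$ is given the word metric they define. The {\em free solvable group} of rank $r$ and derived length $\ell$ is $\FF/\FF^{(\ell)}$, where $\FF^{(\ell)}$ is the $\ell$-th derived subgroup. For a quotient $G$ of $\FF$ whose relators all have even length, $G^2$ denotes the index two subgroup of elements of even length.

\begin{thm}\label{thm:solvable}
For each $1<p<\infty$ there is $r_0$ such that the following holds for every free solvable group $G$ of rank $r\ge r_0$ and derived length $\ell\ge2$.
\begin{enumerate}
\item There is a constant $C$ such that $\|\sup_n\sigma_n|f|\|_p\le C\|f\|_p$ for every measure-preserving action on a $\sigma$-finite space $X$ and every $f\in L^p(X)$.
\item If $X$ is a probability space and $f\in L^p(X)$, then $\sigma_{2n}f\to\EE[f|G^2]$ almost everywhere and in $L^p$.
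\end{enumerate}
\end{thm}

Here the rank depends on $p$. There is also a single group which serves for all exponents.

\begin{thm}\label{thm:allp}
There is a quotient $G$ of a finitely generated free group, solvable of derived length at most $3$ and of exponential growth, for which both conclusions of Theorem \ref{thm:solvable} hold for every $1<p<\infty$.
\end{thm}

As in the free group, the character $g\mapsto(-1)^{|g|}$ forces the restriction to even radii. It disappears on passing to $G^2$.

\begin{cor}\label{cor:balls}
Let $G$ and $p$ be as in Theorem \ref{thm:solvable} or Theorem \ref{thm:allp}, and give $G^2$ the generating set $S_2$. Then $G^2$ is solvable of exponential growth, its ball averages are pointwise ergodic in $L^p$, and its Hardy--Littlewood operator is bounded on $\ell^p(G^2)$.
\end{cor}

\begin{remark}
The proof also shows that these groups have purely exponential growth: $\mu^n\le|S_n|\le\frac{100}{99}\mu^n$ for some $\mu>1$. It says nothing about small ranks or about $p=1$.
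\end{remark}

We obtain Theorem \ref{thm:solvable} from a result on groups of the form $\FF/[N,N]$. Let $N$ be a normal subgroup of $\FF$, let $Q=\FF/N$, and let $\cC$ be the Cayley graph of $Q$. Given an integer $A\ge1$, call $N$ {\em $A$-symmetric} if the $2r$ letters have distinct images in $Q$ and there is a homomorphism $h:Q\to\ZZ^A$ such that:
\begin{itemize}
\item every letter is sent to $0$ or to a signed basis vector $\pm e_i$, and at most half of the letters are sent to $0$;
\item for each signed permutation $\tau$ of the coordinates, some automorphism $\gamma$ of the unlabelled graph $\cC$ fixes the identity and satisfies $h\circ\gamma=\tau\circ h$.
\end{itemize}

\begin{thm}\label{thm:main}
Let $B\ge3$ be an integer and put $A=2^{11}(B+2)$. There is $r_0$ such that if $r\ge r_0$ and $N$ is $A$-symmetric, then both conclusions of Theorem \ref{thm:solvable} hold for $G=\FF/[N,N]$ and all $B/(B-1)<p<\infty$.
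\end{thm}

To deduce Theorem \ref{thm:solvable}, choose $B\ge3$ with $p>B/(B-1)$, assume also that $r\ge A$, and take $N=\FF^{(\ell-1)}$. Select $A$ disjoint sets of $\lfloor r/A\rfloor$ generators. Let $h$ send the $i$-th set to $e_i$ and the remaining generators to $0$. Permuting and inverting generators gives the required automorphisms.

\subsection{On the ideas behind the proof}

The main idea is due to Bowen and Nevo \cite{BN09}. They regard the horospheres of the free group as the classes of an amenable measure-preserving equivalence relation, for which a maximal inequality is classical. Integrating over the boundary turns horospherical averages into spherical ones, and an automatic ergodicity theorem identifies the limit. We follow the same three steps, with a very distant sphere in place of the boundary. In this form the maximal inequality is also close to Rota's martingale argument \cite{Ro62}, as used by Bufetov \cite{Bu02}.

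What this method needs from a tree is branching. At the midpoint of a geodesic, there should be many ways to leave along a ray which continues both halves geodesically. It turns out to be enough that this hold near the midpoint of a typical geodesic, with polynomial bounds on the exceptions.

To verify it, we represent elements of $\FF/[N,N]$ by flows on $\cC$, following \cite{DLS93,MRUV10}. Two geodesics can be concatenated if their paths in $\cC$ separate quickly and have no large loops near the junction. So we must show that the path of a uniformly chosen geodesic is transient, although we have no description of its law. We do this by induction on the radius. If the volumes of spheres are nearly multiplicative up to radius $n$, then the pieces of a geodesic are nearly independent. This gives transience, and transience gives near multiplicativity up to radius $n+1$. Bootstraps of this kind are familiar from the self-avoiding walk \cite{HS92}, though we use no lace expansion. Self-avoiding paths were used to estimate the growth of free solvable groups in \cite{AGG05}.

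\subsection{Outline of the paper}

The horospherical maximal inequality, valid in any group, is proved in \S\ref{sec:horo}. In \S\ref{sec:flows} we give a criterion for concatenating geodesics in $\FF/[N,N]$, and in \S\ref{sec:spheres} we show that it is usually met. Automatic ergodicity is the subject of \S\ref{sec:ergodicity}. The results stated above are proved in \S\ref{sec:proofs}.

\section{A maximal inequality for horospherical relations}\label{sec:horo}

In this section $G$ is any infinite group with a finite symmetric generating set. Order the letters, and let $\nf(g)$ be the lexicographically first geodesic word representing $g$. Such words are called {\em normal}. Let $L$ be the set of normal words, $L_n$ the set of those of length $n$, and $s_n=|L_n|=|S_n|$. Subwords of normal words are normal, so $s_{a+b}\le s_as_b$. We use the same symbol for a word and the element it represents. The {\em positions} of a word $w$ of length $n$ are $0,\dots,n$, and $w[i,j]$ is the subword between positions $i$ and $j$.

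For $\xi\in L$ put
$$P_n(\xi):=\{u\in L_n:\ u\xi\in L\}.$$
If $u\in P_n(\xi)$, then the points $uv^{-1}$ with $v\in P_n(\xi)$ are all at the same distance from $u\xi$. For long $\xi$ they form a piece of a horosphere through the identity.

\begin{thm}\label{thm:horo}
Let $E_n\subset L_n$ for $n\ge0$. Suppose that for all $M\ge n$ and $u,v\in E_n$, at least half of the words $\xi\in L_M$ satisfy $u,v\in P_n(\xi)$. Define
$$H_nf:=s_n^{-2}\sum_{u,v\in E_n}\pi(uv^{-1})f,\qquad H^*f:=\sup_nH_n|f|.$$
Then $\|H^*f\|_p\le\frac{2p}{p-1}\|f\|_p$ for $1<p<\infty$, in every measure-preserving action on a $\sigma$-finite space.
\end{thm}

\begin{proof}
We may take $f\ge0$. Fix $M$, and give $L_{2M}\times X$ the product of the uniform probability measure and the measure on $X$. For $n\le M$, let $\cR_n$ be the equivalence relation in which the class of $(u\xi,x)$, with $|u|=n$, is
$$\{(v\xi,vu^{-1}x):\ v\in P_n(\xi)\}.$$
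These relations preserve the measure, have finite classes, and increase with $n$. Averaging over their classes therefore gives conditional expectations $\mathbb A_n$ onto a decreasing sequence of $\sigma$-finite $\sigma$-algebras. For $F(w,x)=f(x)$, Doob's inequality gives $\|\max_{n\le M}\mathbb A_nF\|_p\le\frac p{p-1}\|f\|_p$.

Now average over the first coordinate. Omitting empty sets $P_n(\xi)$, we have
\begin{align*}
\frac1{s_{2M}}\sum_{w\in L_{2M}}\mathbb A_nF(w,\cdot)
&=\frac1{s_{2M}}\sum_{\xi\in L_{2M-n}}\frac1{|P_n(\xi)|}\sum_{u,v\in P_n(\xi)}\pi(uv^{-1})f\\
&\ge\frac{s_{2M-n}}{2s_{2M}s_n}\sum_{u,v\in E_n}\pi(uv^{-1})f\ \ge\ \frac12H_nf.
\end{align*}
By Jensen's inequality, $\|\max_{n\le M}H_nf\|_p\le\frac{2p}{p-1}\|f\|_p$. Let $M\to\infty$.
\end{proof}

\section{The group $\FF/[N,N]$ and its geodesics}\label{sec:flows}

From now on $A$ and $B$ are as in Theorem \ref{thm:main}, $N$ is $A$-symmetric, and $G=\FF/[N,N]$. The graph metric of $\cC$ is denoted by $d$.

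\subsection{Flows}

A word $w$ traces a path $\bar w_0=e,\bar w_1,\bar w_2,\dots$ in $\cC$, ending at the image $\bar w$ of $w$ in $Q$. Its {\em flow} is the integral $1$-chain of this path. Since $N=\pi_1(\cC)$ and $N/[N,N]=H_1(\cC)$, two words are equal in $G$ exactly when they have the same flow.

An automorphism of $\cC$ fixing $e$ permutes the paths from $e$ and their flows, so it induces a length-preserving bijection of $G$. Consequently, {\em if $w$ is uniform in $L_n$, then the law of $\bar w$ is invariant under all automorphisms of $\cC$ fixing $e$.}

We also recall the description of geodesics from \cite{DLS93,MRUV10}. Let $\varphi$ be the flow of a word with $\bar w\ne e$, and let $\Gamma$ be the graph formed by the edges on which $\varphi\ne0$. The vertices $e$ and $\bar w$ lie in the same component of $\Gamma$. Suppose $T$ is a set of further edges such that $\Gamma\cup T$ is connected. Take $|\varphi|$ copies of each edge of $\Gamma$, directed by $\varphi$, and two opposite copies of each edge of $T$. An Euler path in this directed graph is a word of length $\|\varphi\|_1+2|T|$ with flow $\varphi$. Conversely, a word with flow $\varphi$ which uses the set $T$ of edges outside $\Gamma$ has at least this length. Thus for a geodesic word the set $T$ has the least possible size, and each edge of $\Gamma$ is traversed exactly $|\varphi|$ times.

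\subsection{Clean positions}

Put $\alpha=1/32$. Let $m_0\ge2$ be an integer, to be fixed in \S\ref{sec:spheres}, so large that
\begin{equation}\label{eq:m0}
8\sum_{k\ge m_0}2^{-k^\alpha/2}<1.
\end{equation}

\begin{defn}
Let $k$ and $i<j$ be positions of a word $w$. Put $m=j-i$, and let $D$ be the distance from $k$ to the interval $[i,j]$. The pair $(i,j)$ is an {\em obstruction at $k$} if one of the following holds:
\begin{itemize}
\item[(O1)] $D=0$, $m\ge m_0$ and $d(\bar w_i,\bar w_j)<m^{2\alpha}$;
\item[(O2)] $\bar w_i=\bar w_j$, and either $D<m_0$ or $m>D^\alpha$.
\end{itemize}
Its {\em radius} is $\max(|i-k|,|j-k|)$. A position with no obstruction is {\em clean}.
\end{defn}

\begin{thm}\label{thm:glue}
If the position between $u$ and $v$ is clean in the word $w=uv$, then $\nf(w)=\nf(u)\nf(v)$.
\end{thm}

\begin{proof}
We may assume that $u$ and $v$ are nonempty. It suffices to show that every geodesic from $e$ to $w$ in $G$ passes through $u$. Renumber the positions so that the clean one is $0$, and put $U=\{\bar w_i:i\le0\}$ and $V=\{\bar w_i:i\ge0\}$. By (O2), $U\cap V=\{\bar w_0\}$, the path visits $\bar w_0$ only once, and its endpoints are distinct. Let $\varphi$ and $\Gamma$ be as above, and let $\Gamma_0$ be the component of $\Gamma$ containing the endpoints. Exactly two edges of $\Gamma$ meet $\bar w_0$, and $|\varphi|=1$ on both.

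We first claim that
\begin{equation}\label{eq:island}
\bar w_k\notin\Gamma_0\quad\Longrightarrow\quad |k|\ge m_0\ \text{ and }\ d(\bar w_k,\Gamma_0)\le|k|^\alpha.
\end{equation}
Follow a path in $\Gamma_0$ from the initial to the terminal vertex of $w$, and stop at the first vertex which $w$ visits at some time $j\ge k$. This vertex is also visited at a time $i\le k$. Indeed, either it is the initial vertex, or $w$ traverses the edge joining it to its predecessor, which is visited only before time $k$. So $\bar w_i=\bar w_j\in\Gamma_0$ with $i<k<j$. Since $(i,j)$ does not satisfy (O2), the claim follows.

Take a geodesic word for $w$, and let $T$ be the set of its edges outside $\Gamma$. By minimality of $T$, contracting each component of $\Gamma$ turns $\Gamma\cup T$ into a tree whose leaves are contracted components. Root this tree at $\Gamma_0$. Cutting $T$ at the vertices of $\Gamma$ divides it into {\em pieces}. Each piece $Y$ is a tree whose leaves are precisely its vertices in $\Gamma$. One leaf is nearest the root. The others, called {\em lower leaves}, lie outside $\Gamma_0$.

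Let $z=\bar w_k$ be a lower leaf of $Y$. On the path from the top of $Y$ to $z$, every segment whose interior vertices have degree two in $Y$ has length at most $|k|^\alpha$. Otherwise we could delete that segment and reconnect $z$ to $\Gamma_0$ using (\ref{eq:island}), and so make $T$ smaller.

Suppose that $Y$ has a leaf in $U$ and a leaf in $V$, possibly the same one. Then some vertex $y$ of $Y$ satisfies $|d(y,U)-d(y,V)|\le1$. Let $z=\bar w_k$ be a lower leaf at or below $y$. By (O1), the distance from $z$ to one of the sets $U,V$ is at least $|k|^{2\alpha}$, and $z$ belongs to the other. Hence
$$|k|^{2\alpha}\le2d(y,z)+1.$$
Let $b(z)$ count the vertices with at least two children on the path from $y$ to $z$. By the preceding paragraph, $d(y,z)\le(b(z)+1)|k|^\alpha$. Therefore $b(z)\ge|k|^\alpha/2-2$, and (\ref{eq:m0}) gives $\sum_z2^{-b(z)}<1$. This is impossible, because a walk which descends from $y$ by choosing a uniform child at each step ends at $z$ with probability at most $2^{-b(z)}$.

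So each piece is attached only to $U\setminus\{\bar w_0\}$ or only to $V\setminus\{\bar w_0\}$. Thus $\Gamma\cup T$ consists of two subgraphs which meet only at $\bar w_0$, each with a single edge there. The geodesic traverses each of these two edges once. The flow of its part before $\bar w_0$ is therefore the restriction of $\varphi$ to the first subgraph, which is the flow of $u$.
\end{proof}

\section{Typical geodesics}\label{sec:spheres}

\subsection{Statement of the main estimate}

A {\em test word} is a random word $uxv$ in which $x$ is a fixed word of length $0$ or $1$, the words $u$ and $v$ are independent, and each of them is a uniform normal word of some fixed length or the inverse of one.

\begin{prop}\label{prop:key}
There are $0<\eps\le1/100$, $m_0$ and $r_0$, depending only on $B$, with the following property. If $r\ge r_0$, there are positive numbers $\eps_t$ with
\begin{equation}\label{eq:epst}
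\sum_{t\ge1}\sqrt{\eps_t}\le\eps,\qquad \eps_t=O(t^{-4B-4}),
\end{equation}
such that:
\begin{enumerate}
\item $s_{a+b}\ge(1-\eps)s_as_b$ for all $a,b\ge0$;
\item at any given position of a test word, the probability of an obstruction of radius $t$ is at most $\eps_t$.
\end{enumerate}
\end{prop}

Let $\mathrm H(n)$ be the assertion that (1) holds whenever $a+b\le n$. Suppose it holds, and let $m=m_1+\dots+m_k\le n$. Then a uniform word in $L_m$ is a concatenation of independent uniform words in $L_{m_1},\dots,L_{m_k}$, conditioned on an event of probability at least $(1-\eps)^{k-1}$. So its law is at most $(1-\eps)^{1-k}$ times the product law, and is within $(k-1)\eps$ of it in total variation. We refer to this as {\em cutting}.

\subsection{Spreading in $\ZZ^A$}

Call a measure on $\ZZ^A$ {\em symmetric} if it is invariant under signed permutations. Its largest atom is denoted by $\|\cdot\|_\infty$. The next lemma uses Hal\'asz's method of level sets \cite{Ha77}.

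\begin{lem}\label{lem:fourier}
If $\nu$ is a symmetric probability measure on $\ZZ^A$ with $\|\nu\|_\infty\le1/2$, then $\|\nu^{*k}\|_\infty\le C_Ak^{-A/2}\|\nu\|_\infty$ for all $k\ge2$.
\end{lem}

\begin{proof}
On the torus $\TT^A$ put $\psi=(1-|\hat\nu|^2)^{1/2}$. If $Y$ is the difference of two independent samples of $\nu$, then $\psi(\theta)^2=\frac12\EE|1-e^{2\pi i\theta\cdot Y}|^2$. So $\psi$ is subadditive. It is also invariant under signed permutations. Let $a(\eta)$ be the measure of $\{\psi\le\eta\}$, and let $a_1(\eta)$ be that of $\{t\in\TT:\psi(te_1)\le\eta\}$.

Subtracting from $\theta$ its reflection in the $i$-th coordinate shows that $\psi(2\theta_ie_i)\le2\psi(\theta)$. Since doubling preserves Haar measure, this and subadditivity give
$$a(\eta)\le a_1(2\eta)^A,\qquad a_1(\eta)^A\le a(A\eta).$$
By Parseval's identity, $a(1/2)\le\frac43\|\nu\|_2^2\le\frac43\|\nu\|_\infty<1$. Nonempty compact sets $U,V\subset\TT$ satisfy $|U+V|\ge\min(1,|U|+|V|)$ \cite{Kn56}, so $a_1(j\eta)\ge\min(1,ja_1(\eta))$ for integers $j\ge1$.

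For $\eta\le\eta_0:=1/(4A)$, take $j=\lfloor\eta_0/\eta\rfloor$. Then $a_1(2j\eta)^A\le a(1/2)<1$, and hence
$$a(\eta)\le j^{-A}a(1/2)\le\tfrac43(8A\eta)^A\|\nu\|_\infty.$$
Inserting this bound in
$$\|\nu^{*k}\|_\infty\le\int|\hat\nu|^k\le\int_{\psi\le\eta_0}e^{-k\psi^2/2}+e^{-(k-2)\eta_0^2/2}\|\nu\|_2^2$$
proves the lemma.
\end{proof}

Fix an integer $K\ge6$ so large that $2C_A(K/3)^{-A/2}\le K^{-A/4}$, and that $K$ fair coins show at least $K/3$ heads with probability at least $3/4$. Put $\eps=1/(100K)$. Let $\lambda_m$ be the law of $h(\bar w)$ for $w$ uniform in $L_m$. It is symmetric, by \S\ref{sec:flows}.

\begin{lem}\label{lem:scales}
Assume $\mathrm H(n)$. For each power $T=K^j\le n$ there is a symmetric probability measure $\nu_T\le2\lambda_T$ with $\|\nu_T\|_\infty\le\frac12T^{-A/4}$.
\end{lem}

\begin{proof}
Take $\nu_1=\lambda_1$. Suppose $\nu_T$ is given and $KT\le n$. Write $\lambda_T=\frac12(\nu_T+\nu')$ with $\nu'$ a symmetric probability measure. Expand $\lambda_T^{*K}$, and let $\kappa$ be the sum of the terms with at least $K/3$ factors $\nu_T$. Then $\kappa$ is symmetric and has mass at least $3/4$. By Lemma \ref{lem:fourier}, $\|\kappa\|_\infty\le\frac12K^{-A/4}\|\nu_T\|_\infty$. By cutting, $\lambda_{KT}$ is within $1/4$ of $\lambda_T^{*K}$ in total variation. So $\min(\kappa,\lambda_{KT})$ has mass at least $1/2$, and we let $\nu_{KT}$ be its normalization.
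\end{proof}

This controls only half of the measure $\lambda_T$. A longer word, however, has many chances to meet that half.

\begin{lem}\label{lem:atoms}
Assume $\mathrm H(n)$ and let $1\le m\le n$. Then $\|\lambda_m\|_\infty\le Cm^{1-A/8}$, where $C$ depends only on $A$. Moreover, $\PP(\bar w=g)\le1/r$ for $w$ uniform in $L_m$ and every $g\in Q$.
\end{lem}

\begin{proof}
Let $T$ be the largest power of $K$ with $T\le\sqrt m$, and put
$$W=\{z\in\ZZ^A:\lambda_T(z)\le2T^{-A/4}\}.$$
Outside $W$ we have $\nu_T\le\lambda_T/4$. So $\nu_T(W)\ge3/4$ and $\lambda_T(W)\ge3/8$.

Divide $w$ into $\lfloor m/T\rfloor$ blocks of length $T$ and a remainder. By cutting, the probability that no block has its $h$-value in $W$ is at most $(2/3)^{\lfloor\sqrt m\rfloor}$. Now fix $z\in\ZZ^A$ and one block, and cut only at the two ends of that block. Given the two outer pieces, the equation $h(\bar w)=z$ determines the $h$-value of the block. So the probability that this value lies in $W$ and $h(\bar w)=z$ is at most $4T^{-A/4}$. Summing over the blocks gives
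$$\lambda_m(z)\le(2/3)^{\lfloor\sqrt m\rfloor}+4m(\sqrt m/K)^{-A/4},$$
which proves the first assertion. For the second, the last letter of $w$ is determined by $\bar w$ and the other letters, and $s_{m-1}/s_m\le((1-\eps)2r)^{-1}$.
\end{proof}

\subsection{Proof of the main estimate}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Assume $\mathrm H(n)$, and let $w=uxv$ be a test word with $|u|,|v|\le n$. Consider positions $i<j$ and put $m=j-i$. If $m=1$ they cannot form an obstruction. If $m\ge2$, then $w[i,j]$ meets one of $u,v$ in a subword of length at least $m/3$. That subword is independent of the rest of $w[i,j]$. By cutting, the law of its value in $G$ is at most twice the uniform law on a sphere.

The map $h$ sends the ball of radius $m^{1/16}$ in $\cC$ to a set of at most $(3m^{1/16})^A$ points. So Lemma \ref{lem:atoms} gives
\begin{equation}\label{eq:pair}
\PP\big(d(\bar w_i,\bar w_j)<m^{2\alpha}\big)\le\chi(m):=C_1m^{1-A/16},\qquad \PP(\bar w_i=\bar w_j)\le2/r,
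\end{equation}
where $C_1$ depends only on $A$.

At a given position there are at most $4t$ pairs of radius $t$. Such a pair can satisfy (O1) only if $m\ge\max(t,m_0)$. It can satisfy (O2) only if $t\le m_0+2m^{32}$. Let $m(t)$ be the least positive integer $m$ satisfying this last inequality. The probability of an obstruction of radius $t$ is then at most
$$\eps_t:=4t\,\chi\big(\max(t,m_0)\big)+4t\min\big(2/r,\chi(m(t))\big).$$
These numbers do not depend on $n$, and $\eps_t=O(t^{2-A/512})=O(t^{-4B-6})$.

Choose $m_0$ satisfying (\ref{eq:m0}) so large that the square roots of the first terms sum to at most $\eps/2$. By dominated convergence, we can then choose $r_0$ so that the same holds for the second terms when $r\ge r_0$. This gives (\ref{eq:epst}).

We have shown that $\mathrm H(n)$ implies (2) for $|u|,|v|\le n$. Now let $a,b\ge1$ with $a+b=n+1$, and take $u\in L_a$ and $v\in L_b$ independent and uniform. Their junction is clean with probability at least $1-\eps$, and then $uv\in L$ by Theorem \ref{thm:glue}. This proves $\mathrm H(n+1)$. Since $\mathrm H(1)$ is trivial, both assertions follow by induction.
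\end{proof}

Henceforth $r\ge r_0$. By (1) and Fekete's lemma, $\mu^n\le s_n\le(1-\eps)^{-1}\mu^n$ for some $\mu\ge(1-\eps)2r$. In particular $G$ has exponential growth.

\subsection{Regular positions}

We now locate the positions at which a geodesic branches.

\begin{defn}
A word $u$ is {\em blocked at radius $t$} if, for more than $\sqrt{\eps_t}\,s_t$ words $\xi\in L_t$, the junction of $u\xi$ has an obstruction of radius $t$. It is {\em open} if it is blocked at no radius.

A position $k$ of a word $w$ of length $n$ {\em fails at radius $t$} if it has an obstruction of radius $t$, or if $w[0,k]$ or $w[k,n]^{-1}$ is blocked at radius $t$. It is {\em regular} if it fails at no radius.
\end{defn}

A suffix of an open word is open. Failure at radius $t$ depends only on the $t$ letters on either side of the position. If $w[0,k]$ and $w[k,n]$ are independent uniform normal words, then Proposition \ref{prop:key}(2) and Markov's inequality give
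\begin{equation}\label{eq:fail}
\PP(k\text{ fails at radius }t)\le\eps_t+2\sqrt{\eps_t}\le3\sqrt{\eps_t}.
\end{equation}

\begin{lem}\label{lem:open}
Put $E_0=L_0$, and for $n\ge1$ let $E_n$ be the set of normal forms of open geodesic words of length $n$. These sets satisfy the hypothesis of Theorem \ref{thm:horo}.
\end{lem}

\begin{proof}
Let $u$ be open of length $n\le M$, and let $\xi$ be uniform in $L_M$. An obstruction at the junction of $u\xi$ has radius $t\le M$, and involves only the first $t$ letters of $\xi$. By cutting, the probability that there is one is at most $2\sum_t\sqrt{\eps_t}\le2\eps$. If there is none, then $\nf(u)\xi\in L$ by Theorem \ref{thm:glue}. Since $4\eps<1/2$, the lemma follows.
\end{proof}

\begin{lem}\label{lem:regular}
There is a function $\delta(m)=C(1+m)^{-B}$ with the following property. Let $I\subset[0,n]$ be an interval of $m+1$ consecutive integers. Among the words $w$ of length $n$ such that $w[0,k]$ and $w[k,n]$ are normal for all $k\in I$, at most $\delta(m)s_n$ have no regular position in $I$.
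\end{lem}

\begin{proof}
There are at most $2s_n$ such words in all, so we may assume $m\ge4$. Put $\rho=\lfloor\sqrt m\rfloor$ and $b=\lfloor m/2\rho\rfloor$. Choose $b$ consecutive subintervals of $I$ of length $2\rho$, and suppose that none of their midpoints is regular.

By (\ref{eq:fail}) and (\ref{eq:epst}), the number of words in which some midpoint fails at a radius greater than $\rho$ is at most
$$6bs_n\sum_{t>\rho}\sqrt{\eps_t}=O(m^{-B})s_n.$$
In the remaining words every midpoint fails at a radius at most $\rho$, and this is decided within its own subinterval. Cut such a word at all the endpoints and midpoints. The $2b+2$ pieces are normal. So by (\ref{eq:fail}) the number of these words is at most $(3\eps)^b(1-\eps)^{-2b-1}s_n\le2^{-b}s_n$.
\end{proof}

\begin{cor}\label{cor:local}
The number of triples $(y,z,v)\in L_a\times L_m\times L_b$ with $yz\in L$, $zv\in L$ and $yzv\notin L$ is at most $\delta(m)s_{a+m+b}$.
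\end{cor}

\begin{proof}
Each position in $[a,a+m]$ divides $yzv$ into two normal words. By Theorem \ref{thm:glue}, none of these positions is clean.
\end{proof}

\section{Automatic ergodicity}\label{sec:ergodicity}

Let $\pi$ be a unitary representation of $G$, and let $f$ be a vector. For $z\in L$, let $V_j(z)$ be the average of $\pi(v)f$ over the words $v\in L_j$ with $zv\in L$. It is $0$ if there are none. The inverses of these words form a horospherical ball. The result of this section says that most such averages detect only the $G^2$-invariant part of $f$.

\begin{thm}\label{thm:ergodicity}
Suppose $f$ is orthogonal to the $G^2$-invariant vectors. Then for large $j$ there are sets $Z_j\subset L_j$ with $|Z_j|\ge(1-5\eps)s_j$ and
$$\lim_{j\to\infty}\max_{z\in Z_j}\|V_j(z)\|=0.$$
\end{thm}

We may assume $\|f\|=1$. The proof rests on a comparison of the averages at two scales.

\begin{lem}\label{lem:twoscales}
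There is a non-increasing sequence $\eta_j\to0$ such that the following holds for all large $j$ and all $n\ge j$. Let $x$ be a word of length $0$ or $1$, and put $k=|x|+n+j$. Let $y\in L_k$ and $c\in L_n$ be independent and uniform, and let $z$ consist of the last $j$ letters of $c$. Then
\begin{equation}\label{eq:twoscales}
\PP\big(\|V_k(y)-\pi(xc)V_j(z)\|>\eta_j\big)\le5\eps.
\end{equation}
\end{lem}

\begin{proof}
Let $w$ be uniform in $L_M$, and write $w_{(j)}=w[0,M-j]$. The vectors
$$\Phi_j=\pi(w_{(j)})V_j(w_{(j)})=\EE\big[\pi(w)f\,\big|\,w_{(j)}\big]$$
form a reverse martingale. With $a_j^M=\EE\|\Phi_j\|^2$, we have $\EE\|\Phi_j-\Phi_k\|^2=a_j^M-a_k^M$ for $j\le k$. Pass to a sequence $M\to\infty$ along which every $a_j^M$ converges, say to $a_j$. The numbers $a_j$ decrease to a limit $a_\infty$.

Every continuation of $w_{(j)}$ is also a continuation of its last $j$ letters. Averages of unit vectors over nonempty sets $Y\subset Y'$ differ by at most $2|Y'\setminus Y|/|Y'|$. So Corollary \ref{cor:local} gives
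\begin{equation}\label{eq:context}
\EE\big\|V_j(w_{(j)})-V_j(w[M-2j,M-j])\big\|\le2\delta(j).
\end{equation}
Write $w=y'yc'v$ with $|y|=k$, $|c'|=k-j$ and $|v|=j$. Let $z$ be the last $j$ letters of $c'$, and put $\Delta(w)=\|V_k(y)-\pi(c')V_j(z)\|$. Apply (\ref{eq:context}) for both $j$ and $k$. For all large $M$ in our sequence, we obtain
$$\EE\Delta\le(a_j^M-a_k^M)^{1/2}+4\delta(j)\le\eta_j^2,\qquad\text{where }\ \eta_j^2:=(a_j-a_\infty)^{1/2}+5\delta(j).$$

Now let $y',y,c,v$ be independent uniform normal words of lengths $M-2k$, $k$, $n$, $j$. The words $y'y$ and $cv$ are both normal with probability at least $1-2\eps$, and given this they are independent and uniform. By Proposition \ref{prop:key}(2), both ends of $x$ in $y'yxcv$ are then clean with probability at least $1-2\eps$. So Theorem \ref{thm:glue} shows that $y'yxcv\in L$ with probability at least $1-4\eps$. Each word of $L_M$ arises in this way with probability at most $2r/s_M$. By Markov's inequality, the probability in (\ref{eq:twoscales}) is at most $4\eps+2r\eta_j$.
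\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ergodicity}]
Put $\eta'_k=\eta_{\lfloor k/2\rfloor}$. Apply the lemma with $x$ empty and $j=\lfloor k/2\rfloor$, and fix a value of $c$ for which the conditional probability in (\ref{eq:twoscales}) is at most $5\eps$. For large $k$ this gives a vector $f_k=\pi(c)V_j(z)$ such that the set
$$Z_k:=\{y\in L_k:\ \|V_k(y)-f_k\|\le\eta'_k\}$$
has at least $(1-5\eps)s_k$ elements. Since $G^2$ is normal, $f_k$ is orthogonal to the $G^2$-invariant vectors. It remains to show that $f_k\to0$.

Return to the general setting of the lemma. There $y\in Z_k$ with probability at least $1-5\eps$. By cutting, $z\in Z_j$ with probability at least $1-6\eps$. Hence for a proportion at least $1-16\eps>1/2$ of the words $c\in L_n$,
\begin{equation}\label{eq:most}
\|f_{|x|+n+j}-\pi(xc)f_j\|\le3\eta'_j.
\end{equation}
So any two instances of (\ref{eq:most}) with the same $n$ hold for a common $c$.

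First compare the empty word with a letter $x$. This gives $\|f_{k+1}-\pi(x)f_k\|\le6\eta'_j$ for $k\ge2j$. Thus $f_{k+2}-\pi(xx')f_k\to0$ for all letters $x,x'$. Taking $x'=x^{-1}$ shows that $f_{k+2}-f_k\to0$.

Next compare two indices $j,j'$ of the same parity, with $x$ empty. Since $\pi(c)$ is an isometry,
$$\|f_j-f_{j'}\|\le3\eta'_j+3\eta'_{j'}+\|f_{n+j}-f_{n+j'}\|.$$
The last term tends to $0$ as $n\to\infty$. So $\{f_{2j}\}$ and $\{f_{2j+1}\}$ are Cauchy sequences. Their limits are fixed by every $\pi(xx')$, hence by $G^2$, and therefore vanish.
\end{proof}

\section{Proofs of the ergodic theorems}\label{sec:proofs}

\subsection{From horospheres to spheres}

\begin{prop}\label{prop:maximal}
If $B/(B-1)<p<\infty$, then the operator $\sigma^*f:=\sup_n\sigma_n|f|$ is bounded on $L^p(X)$, with a bound independent of the action.
\end{prop}

\begin{proof}
For $w\in L_n$, let $k(w)$ be its largest regular position not exceeding $n/2$, or $0$ if there is none. Write $\sigma_n=\sum_{m\ge0}\sigma_{n,m}$, where
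$$\sigma_{n,m}:=\frac1{s_n}\sum_{w\in L_n,\ n-2k(w)=m}\pi(w).$$
A word in this sum has no regular position in $(k(w),n/2]$. By Lemma \ref{lem:regular}, the total mass of $\sigma_{n,m}$ is at most $C(1+m)^{-B}$.

With $k=k(w)$, the normal forms of $w[0,k]$ and $w[k,2k]^{-1}$ lie in the set $E_k$ of Lemma \ref{lem:open}. Together with $w[2k,n]\in L_m$, they determine $w$. So for $g\ge0$ and $n=2k+m$,
$$\sigma_{n,m}g\le\frac{s_k^2s_m}{s_n}H_k(\sigma_mg)\le2H^*(\sigma_mg).$$
Choose $a$ with $B/(B-1)<a<p$. By H\"older's inequality,
$$\sup_n\sigma_{n,m}|f|\le C(1+m)^{-B(1-1/a)}\big(H^*(\sigma_m|f|^a)\big)^{1/a}.$$
Theorem \ref{thm:horo}, with exponent $p/a$, bounds the $L^p$ norm of the last factor by a constant times $\|f\|_p$, uniformly in $m$. Since $B(1-1/a)>1$, we can sum over $m$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first conclusion is Proposition \ref{prop:maximal}. As $B\ge3$, it includes the exponent $2$. For the second, note that $\sigma_{2n}$ fixes $\EE[f|G^2]$. By the maximal inequality and density, it suffices to prove that $\sigma_nf\to0$ almost everywhere when $\|f\|_\infty\le1$ and $\EE[f|G^2]=0$. Convergence in norm then follows by dominated convergence.

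Apply Theorem \ref{thm:ergodicity} to $f\in L^2(X)$, and put
$$g_j:=\frac1{s_j}\sum_{z\in Z_j}|\pi(z)V_j(z)|,$$
so that $\|g_j\|_2\to0$. Fix an integer $b$ and a large $J$, and let $j$ range over $2J,4J,\dots,2^bJ$. For $n\ge2^{b+1}J$ and $w\in L_n$, write $w=y_jz_jv_j$ with $|z_j|=|v_j|=j$. The $b$ subwords $z_j$ do not overlap. By cutting, the proportion of words with $z_j\notin Z_j$ for every $j$ is at most $(5\eps)^b(1-\eps)^{-2b}\le2^{-b}$.

Classify the other words by the largest $j$ with $z_j\in Z_j$. Membership in the class of $j$ depends only on the prefix $y_jz_j$. Let $Y_j$ be the set of these prefixes. The class contributes
$$\frac1{s_n}\sum_{yz\in Y_j}\pi(yz)\sum_{v\in L_j:\ yzv\in L}\pi(v)f$$
to $\sigma_nf$. By Corollary \ref{cor:local}, replacing the condition $yzv\in L$ by $zv\in L$ changes this function by at most $\delta(j)$. After this change, its absolute value is at most
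$$\frac{s_{n-2j}s_j^2}{s_n}\,\sigma_{n-2j}g_j\le2\sigma^*g_j.$$
Therefore
$$\Big\|\limsup_{n\to\infty}|\sigma_nf|\Big\|_2\le2^{-b}+\sum_{i=1}^b\big(\delta(2^iJ)+C\|g_{2^iJ}\|_2\big).$$
Let $J\to\infty$ and then $b\to\infty$.
\end{proof}

\subsection{The full range of exponents}

\begin{proof}[Proof of Theorem \ref{thm:allp}]
Take $B=3$ and the corresponding $A$ and $r_0$. Let $q\ge2$ and $\Lambda=(\ZZ/q\ZZ)\wr\ZZ$, with lamps at the half-integers and the lamplighter at an integer. Use the $q$ generators which move one step to the right and add a given residue to the lamp crossed. Let $Q=\Lambda^A$, with the $r=Aq$ generators of its factors, and choose $q$ so that $r\ge r_0$. Let $N$ be the kernel of $\FF\to Q$, and let $h$ record the positions of the $A$ lamplighters. Permuting the factors and reflecting the lines shows that $N$ is $A$-symmetric. Since $Q$ is metabelian, $G=\FF/[N,N]$ has derived length at most $3$.

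The graph $\cC$ has further automorphisms fixing $e$. Choose a lamp, and add a constant to it whenever its lamplighter is on the far side of it from $0$. This preserves adjacency, because a lamp can be changed arbitrarily when it is crossed. So the orbit of $g\in Q$ under the stabilizer of $e$ has at least $q^{\|h(g)\|_1}$ points. By \S\ref{sec:flows}, a uniform normal word of any given length has image $g$ with probability at most $q^{-\|h(g)\|_1}$.

Repeat the proof of Lemma \ref{lem:atoms} with $W=\{z:\|z\|_1\ge T^{1/4}/4\}$. For $T\ge256$, the complement of $W$ has at most $(3T^{1/4}/4)^A$ points, so again $\nu_T(W)\ge3/4$. For large $m$, a uniform $w\in L_m$ therefore satisfies
$$\max_{g\in Q}\PP(\bar w=g)\le(2/3)^{\lfloor\sqrt m\rfloor}+2mq^{-T^{1/4}/4}\le\exp(-cm^{1/8})$$
with $c>0$. A ball of radius $m^{1/16}$ in $\cC$ has at most $(2r+1)^{m^{1/16}}$ vertices. So the function $\chi$ in (\ref{eq:pair}) can be replaced by a smaller positive decreasing function which decays faster than every power. The resulting numbers $\eps_t$ satisfy (\ref{eq:epst}) for every $B$. The arguments after Proposition \ref{prop:key} use only its conclusions, so they now apply to every $1<p<\infty$.
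\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:balls}]
The sphere of radius $n$ in $G^2$ for the generating set $S_2$ is $S_{2n}$. Given an action of $G^2$ on $X$, the induced action of $G$ consists of two copies of $X$, on one of which $G^2$ acts in the original way. So the maximal inequality for $\{\sigma_{2n}\}$ holds on $X$, and $\sigma_{2n}f\to\EE[f|G^2]$ when $X$ is a probability space. The ball averages of $G^2$ are convex combinations of the $\sigma_{2n}$, in which the weight of each fixed radius tends to zero. They inherit both properties.
\end{proof}

\end{document}
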